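\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcounter{stepctr}[section]
\newcommand{\step}[1]{\par\bigskip\refstepcounter{stepctr}\noindent Step \thestepctr: #1.\par\smallskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\e}{\epsilon}
\newcommand{\dimh}{\dim_{\mathrm H}}
\newcommand{\dima}{\dim_{\mathrm A}}
\newcommand{\ubox}{\overline\dim_{\mathrm B}}
\newcommand{\lbox}{\underline\dim_{\mathrm B}}

\begin{document}
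\title{The sharp sum-product inequality for Assouad dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $0<s\le 1/40$, and let $A,B\subset\R$ be Borel sets of Hausdorff dimension at least $s$. We prove that one of $A+B$ and $AB$ has Assouad dimension at least $7s/4$, and that $7/4$ is best possible. More precisely, the square roots of the amounts by which the two dimensions fall short of $2s$ add up to at most $\sqrt s$, and the whole of this curve is sharp. We also construct, for every $s<1/2$, an Ahlfors regular set $A$ of dimension at least $s$ for which $A+A$ and $AA$ both have upper-box dimension at most $7s/4+\e$. Thus the fractal analogue of the Erd\H os--Szemer\'edi conjecture fails even when the scale may be chosen freely.
\end{abstract}
\maketitle

\section{Introduction}

A Borel subring of $\R$ has Hausdorff dimension $0$ or $1$, by work of Edgar and Miller \cite{EM} and of Bourgain \cite{Bou}. Bourgain's proof went through the discretised ring problem of Katz and Tao \cite{KT}. It shows that a set of dimension $0<s<1$ grows by a definite amount under addition or under multiplication. The size of this amount is known when $s\ge 2/3$ (see \cite{MO} and the discussion in \cite{DO}), where it is dictated by the lack of room in the line. We are concerned with small $s$, which is the counterpart of the Erd\H os--Szemer\'edi problem for finite sets.

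In this range the Furstenberg set theorem of Ren and Wang \cite{RW}, fed into the argument of Elekes \cite{Ele}, gives the exponent $5/4$. Demeter and O'Regan \cite{DO} reached $43/34$ for sums and ratios. Cushman and O'Regan \cite{CO} then proved
\begin{equation}\label{eq.co}
\max\{\ubox(AA),\lbox(A+A)\}\ge 29s/23\qquad\text{when }\dimh A=s\le 1/2,
\end{equation}
and raised the question of whether $2s$ should be expected for small $s$. For Ahlfors regular sets of dimension at most $1/2$, Orponen and Shmerkin \cite{OS} obtained the exponent $3/2$ at every small scale; see also the companion paper \cite{CSWZ}. For finite sets of reals the exponent $2$ was disproved by Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ}, and the true exponent is unknown.

We solve the problem for small $s$ when growth is measured by the Assouad dimension $\dima$. This dimension was used in a sum-product setting by Fraser \cite{Fra}, for sets such as $AA+A$. We write $x_+=\max\{x,0\}$.

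\begin{theorem}\label{thm.main}
Let $0<s\le 1/40$, and let $A,B\subset\R$ be Borel sets with $\dimh A\ge s$ and $\dimh B\ge s$. Then
\[
\sqrt{(2s-\dima(A+B))_+}+\sqrt{(2s-\dima(AB))_+}\le\sqrt s .
\]
In particular,
\[
\max\{\dima(A+B),\dima(AB)\}\ge 7s/4 .
\]
\end{theorem}

No regularity is assumed, and one may take $A=B$. Near its endpoints the inequality says that if one of the two dimensions is at most $(1+\eta)s$, with $0\le\eta\le1$, then the other is at least $(2-\eta^2)s$.

Theorem \ref{thm.main} is a consequence of a statement about upper-box dimension, in which Assouad dimension appears only as a porosity hypothesis.

\begin{theorem}\label{thm.box}
Let $s>0$, and let $A,B\subset\R$ be compact sets with $\dimh A\ge s$ and $\dimh B\ge s$. Suppose that $A+B$ and $AB$ have Assouad dimension less than $1/20$. Then
\[
\sqrt{(2s-\ubox(A+B))_+}+\sqrt{(2s-\ubox(AB))_+}\le\sqrt s .
\]
\end{theorem}

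To deduce Theorem \ref{thm.main}, note that both of its dimensions are at least $s$. So there is nothing to prove unless both are less than $2s\le 1/20$. In that case apply Theorem \ref{thm.box} to compact subsets of dimension close to $s$, and use $\ubox\le\dima$.

Both theorems are sharp along the whole curve.

\begin{theorem}\label{thm.example}
Let $0<s<1/2$ and $\e>0$, and let $p,q>0$ satisfy $p+q=1$. There are compact Ahlfors regular sets $A,B\subset(0,\infty)$ of dimension at least $s$ such that
\begin{align*}
\max\{\dima(A+B),\ubox(A+A)\}&\le (2-p^2)s+\e,\\
\max\{\dima(AB),\ubox(AA)\}&\le (2-q^2)s+\e .
\end{align*}
\end{theorem}

Taking $p=q=1/2$ answers the question from \cite{CO} in the negative. The exponent in \eqref{eq.co} cannot exceed $7/4$, even with upper-box dimension in both places.

Two limitations should be stated. Since $\dima$ can exceed $\ubox$, Theorem \ref{thm.main} does not imply \eqref{eq.co}, and the exponent for the box dimensions of arbitrary sets remains open. Also, the examples for Assouad dimension use two different sets, and we do not know whether Theorem \ref{thm.main} can be improved when $A=B$.

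Here is an outline of the proof of Theorem \ref{thm.box}. Choose $X\in A$ and $Y,Z\in B$ independently at random. If $A+B$ is small at scale $\delta^T$, then $Y$ retains entropy once $X+Y$ is known to precision $\delta^T$. We call this entropy the \emph{additive fibre}, and we record the scales $\delta^t$, $t\le T$, that carry it. The \emph{multiplicative fibre} is defined from $Z$ and $XZ$ in the same way. The fibres obey two rules.

The first rule is that at each scale they must share the available entropy, say in proportions $p$ and $1-p$. By itself this gives the exponent $3/2$. The second rule relates different scales. The identity
\[
Z(X+Y)=YZ+XZ
\]
is an incidence between a point and a line, as in \cite{Ele}. The multiplicative fibre moves the point along the line, and the additive fibre turns the line about the point. Moves of sizes $\delta^v$ and $\delta^u$ combine to a transverse displacement of size $\delta^{u+v}$, and we show that these displacements have nearly full entropy. Porous sets can accommodate this only by giving up much more of the fibres than was gained. So, in effect, the fibres are confined to ranges $[u,T]$ and $[v,T]$ with $u+v=T$. If $u=\theta T$, the two savings are $p(1-\theta)s$ and $(1-p)\theta s$, and Cauchy--Schwarz gives the theorem. Section \ref{sec.profiles} proves precise forms of the two rules. Section \ref{sec.optimise} deals with the fact that $p$ and $\theta$ may vary with the scale. Section \ref{sec.examples} contains the examples.

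The two external ingredients are a projection theorem of Wu \cite{Wu}, for the first rule, and Shmerkin's inverse theorem \cite{Shm}, for the second. The idea of finding product structure in thin rectangles and then applying an inverse theorem comes from \cite{Orp,Wu,OS}, which build on \cite{Hoc}. Tracking position, direction and transverse coordinate at three separate scales follows Cohen, Pohoata and Zakharov \cite{CPZ}.

\section{Preliminaries}

Throughout we fix
\[
\Delta=1/20,\qquad C=\frac{\Delta}{1-2\Delta}=1/18 .
\]
Let $N_r$ denote the covering number at scale $r$. We call a set $F$ \emph{$d$-thin} if
\[
N_r(F\cap B(x,R))=O((R/r)^d)\qquad\text{for all $x$ and all $0<r\le R$}.
\]
The Assouad dimension of $F$ is the infimum of such $d$. Implied constants may depend on the sets and measures in Theorem \ref{thm.box}, but not on the parameters $\e,m,\ell,n$ below.

We work in base $M=2^m$, and logarithms and entropies are taken to this base. For a real number $w$ let $w_c=M^{-c}\lfloor M^cw\rfloor$. For discrete random variables $W$ and $\cD$, the \emph{information} is the random variable
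\[
\iota(W\mid\cD)=-\log\PP(W\mid\cD),
\]
where the probability is evaluated at the observed values. Its mean is $H(W\mid \cD)$. We say that $\cD'$ \emph{almost determines} $\cD$ if $\cD$ takes $O(1)$ values once $\cD'$ is fixed. In that case $H(W\mid\cD')\le H(W\mid\cD)+O(1/m)$. We use three elementary facts.
\begin{enumerate}[(E1)]
\item If $\PP'$ is obtained by conditioning $\PP$ on an event, then $H_{\PP'}(W\mid\cD)\le\E_{\PP'}\,\iota_\PP(W\mid\cD)$.
\item If $\cD$ takes at most $K$ values once $\cD'$ is fixed, then $\E M^{\iota(W\mid\cD')-\iota(W\mid\cD)}\le K$.
\item If $W$ takes at most $K$ values once $\cD$ is fixed, then $\E M^{\iota(W\mid\cD)}\le K$.
\end{enumerate}
The first is Gibbs' inequality, and the other two follow by writing out the expectation. By Jensen's inequality, $\E M^\zeta=O(1)$ implies $\E\zeta_+=O(1/m)$.

A \emph{CP-distribution} is a stationary distribution $Q$ for the following Markov chain on probability measures $\eta$ on $[0,1)^2$: choose one of the four dyadic subsquares according to $\eta$, restrict to it, normalise and rescale. Its dimension $\dim Q$ is the $Q$-average of the entropy of this choice, in bits. Ergodic components of CP-distributions are CP-distributions; see \cite{HS}. Let $\pi_\theta(x,y)=x+\theta y$.

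\begin{theorem}[Wu \cite{Wu}]\label{thm.wu}
Let $Q$ be an ergodic CP-distribution. For all but countably many $\theta$,
\[
\int\dimh(\pi_\theta\eta)\,dQ(\eta)\ge\min\{1,\dim Q\}.
\]
\end{theorem}

A set $F\subset M^{-\ell}\Z\cap[0,1)$ is \emph{uniform} if, for each $0\le i<\ell$, all $M$-adic intervals of generation $i$ that meet $F$ have the same number $R_i(F)$ of children that meet $F$. The next statement is \cite[Theorem 2.1]{Shm} with $q=2$, applied to normalised counting measures.

\begin{theorem}[Shmerkin]\label{thm.shm}
For every $\e>0$ and $m_0$ there are $m\ge m_0$ and $\e'>0$ such that the following holds for large $\ell$. Let $\cW,\cE\subset M^{-\ell}\Z\cap[0,1)$ be non-empty and satisfy
\[
\|1_\cW*1_\cE\|_2^2\ge M^{-\e'\ell}\,\#\cW\,(\#\cE)^2 .
\]
Then, after translating $\cW$ and $\cE$ modulo $1$, there are uniform subsets $\cW'\subset\cW$ and $\cE'\subset\cE$ such that $\#\cE'\ge M^{-\e\ell}\#\cE$ and, for each $i$, either $R_i(\cE')=1$ or $R_i(\cW')\ge M^{1-\e}$.
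\end{theorem}

We now put these theorems into the forms that we need. For a measure $\rho$, write $H(\rho)$ for its entropy at scale $1/M$.

\begin{lemma}\label{lem.proj}
Let $\nu$ be a non-atomic, compactly supported probability measure on $\R$. As $m\to\infty$,
\[
\int|H(\rho)-H(\pi_\theta\rho)|\,d\nu(\theta)\to0,
\]
uniformly over probability measures $\rho$ on $\R^2$ whose supports have diameter $O(1)$ and are $2\Delta$-thin, with fixed constants.
\end{lemma}

\begin{proof}
Write $H_k$ for entropy in bits at scale $2^{-k}$. Take any sequence of admissible measures $\rho_j$, and let $m_j\to\infty$. Translate $\rho_j$ by a uniformly random vector in $[0,1)^2$. Choose $0\le i<m_j$ uniformly, and choose a dyadic square of side $2^{-i}$ according to the translated measure. Let $Q_j$ be the law of the normalised and rescaled restriction to this square. Pass to a subsequence along which $Q_j\to Q$ weakly.

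The barycentre of each $Q_j$, and hence of $Q$, is Lebesgue measure. So $Q$-almost every measure gives no mass to dyadic lines, and the Markov chain is continuous at such measures. Each $Q_j$ is stationary up to an error $O(1/m_j)$, so $Q$ is a CP-distribution. The chain rule gives $H_{m_j}(\rho_j)/m_j\to\dim Q$. Thinness of supports passes to weak limits, so almost every ergodic component of $Q$ has dimension at most $2\Delta<1$.

Splitting the scales into blocks of length $k$, and conditioning in each block on the dyadic square at its start, gives the local entropy average bound of \cite{HS}:
\[
\frac{H_{m_j}(\pi_\theta\rho_j)}{m_j}\ge\frac1k\int H_k(\pi_\theta\eta)\,dQ_j(\eta)-O\Big(\frac1k+\frac k{m_j}\Big).
\]
The integrand is within $O(1)$ of a continuous function of $\eta$. Let $j\to\infty$ and then $k\to\infty$. By Fatou's lemma, the lower limit of the left side is at least $\int\dimh(\pi_\theta\eta)\,dQ$. By Theorem \ref{thm.wu}, the ergodic decomposition and Fubini's theorem, this is at least $\dim Q$ for $\nu$-almost every $\theta$. Since $H_{m_j}(\pi_\theta\rho_j)\le H_{m_j}(\rho_j)+O(1)$, bounded convergence finishes the proof.
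\end{proof}

In the next lemma one should think of a line with slope $h$ and intercept $\omega$, and of a point on it with abscissa $k$.

\begin{lemma}\label{lem.local}
Fix $\e>0$, and fix $m\ge1/\e$ as in Theorem \ref{thm.shm}. For $\ell\to\infty$, let $h,k,\omega$ be random elements of $M^{-\ell}\Z\cap[0,1)$, and let $\cC$ be a discrete random variable. Put $W=(\omega+hk)_\ell$. Suppose that
\begin{enumerate}[(a)]
\item $I(k;h,\omega\mid\cC)=o(\ell)$ and $I(h;k,W\mid\cC)=o(\ell)$;
\item $\iota(k_j\mid h,\omega,\cC)\to\infty$ in probability, for some $j=o(\ell)$;
\item once $\cC$ is fixed, $h$ takes values in a $\Delta$-thin set.
\end{enumerate}
Then, for large $\ell$,
\[
H(h\mid\cC)\le C\,\E e+O(\e\ell),\quad\text{where}\quad e=\sum_{i<\ell}\big(\iota(\omega_{i+1}\mid\omega_i,h_{i+1},\cC)-2\Delta\big)_+ .
\]
\end{lemma}

\begin{proof}
Let $\tilde k$ be a conditionally independent copy of $k$ given $(h,\omega,\cC)$. Put $\tilde W=(\omega+h\tilde k)_\ell$ and $\Omega=(\cC,k,\tilde k)$. By (a),
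\[
I(h;k,\tilde k,W\mid\cC)\le I(h;k,W\mid\cC)+I(\tilde k;h,\omega\mid\cC)=o(\ell),
\]
and by symmetry the same holds with $\tilde W$ in place of $W$. Hence the following hold with probability tending to one, by (E2), (E3) and (b) respectively.
\begin{itemize}
\item Both $\iota(h\mid\Omega,W)$ and $\iota(h\mid\Omega,\tilde W)$ equal $\iota(h\mid\cC)+o(\ell)$.
\item Both $\iota(h\mid\cC)$ and $\iota(W\mid\Omega)$ are at most $2\ell$.
\item $|k-\tilde k|\ge M^{-j}$.
\end{itemize}
By (E3), it is enough to show that $\iota(h\mid\cC)\le Ce+K\e\ell$ with probability tending to one, where $K$ is a large constant. Suppose that this inequality fails with probability bounded away from zero. By pigeonholing, we can fix $\Omega$ and find an event of conditional probability $M^{-o(\ell)}$ on which the inequality fails, the three statements above hold, and $\iota(h\mid\cC)$ and $\iota(W\mid\Omega)$ have constant integer parts $\chi$ and $\lambda$.

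With $\Omega$ fixed, the pairs $(h,\omega)$, $(h,W)$ and $(h,\tilde W)$ determine one another. Let $\Gamma$ be the bipartite graph of pairs $(h,W)$ that occur in our event. Each edge has conditional probability $M^{-\chi-\lambda+o(\ell)}$, so $\#\Gamma\ge M^{\chi+\lambda-o(\ell)}$. On $\Gamma$, the variable $h$ takes at most $M^{\chi+1}$ values, and each of $W$ and $\tilde W$ takes at most $M^{\lambda+o(\ell)}$ values. By Cauchy--Schwarz there is a vertex $h^*$ whose neighbourhood $\cW$ meets at least $M^{\chi+\lambda-o(\ell)}$ edges.

The map $h\mapsto E=((\tilde k-k)h)_\ell$ is at most $M^{o(\ell)}$-to-one, and $\tilde W=W+E+O(M^{-\ell})$. Let $\cE$ be the set of values of $E$ on $\Gamma$. Keeping a constant proportion of the edges, we may assume that $\cW$ and $\cE$ have diameter less than $1/2$. At least $M^{\chi+\lambda-o(\ell)}$ pairs in $\cW\times\cE$ have their sums in a set of size $M^{\lambda+o(\ell)}$. Therefore $\#\cE=M^{\chi+o(\ell)}$, and by Cauchy--Schwarz Theorem \ref{thm.shm} applies to translates of $\cW$ and $\cE$.

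Let $S=\{i:R_i(\cW')\ge M^{1-\e}\}$. By (c), $R_i(\cE')=O(M^\Delta)$ for all $i$, and so
\[
\chi\le\Delta\,\#S+O(\e\ell).
\]
On the other hand, a translate of $\cW'$ modulo $1$ consists of values $\omega$ for which $(h^*,\omega)$ occurs in our event. Choose $\omega$ uniformly from this translate. Translation changes the entropy at each scale by $O(1/m)$, so this distribution satisfies $H(\omega_{i+1}\mid\omega_i)\ge1-O(\e)$ for $i\in S$. By Gibbs' inequality, the mean of $\iota(\omega_{i+1}\mid\omega_i,h_{i+1},\cC)$ over the points $(h^*,\omega)$ is at least as large. So at one of these points
\[
e\ge(1-2\Delta)\,\#S-O(\e\ell).
\]
At that point $\iota(h\mid\cC)\le Ce+O(\e\ell)$, which is a contradiction if $K$ is large.
\end{proof}

\section{The additive and multiplicative fibres}\label{sec.profiles}

Suppose that Theorem \ref{thm.box} fails. Decrease $s$ slightly and pass to subsets. We may then assume that $A$ and $B$ are compact, avoid $0$, and support probability measures $\mu$ and $\nu$ which give mass $O(r^s)$ to intervals of length $r$. The sets $B$, $A+B$ and $AB$ are $\Delta$-thin. Moreover there are $g_+,g_\times>0$ such that
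\begin{equation}\label{eq.fail}
\begin{gathered}
N_r(A+B)=O(r^{g_+-2s}),\qquad N_r(AB)=O(r^{g_\times-2s})\qquad(0<r\le1),\\
\sqrt{g_+}+\sqrt{g_\times}>\sqrt s .
\end{gathered}
\end{equation}
In this section we turn these assumptions into a statement about four functions.

\begin{proposition}\label{prop.profiles}
There are Lipschitz functions $f_+,f_\times$ on $[0,1]$ and $F_+,F_\times$ on $\{0\le t\le T\le1\}$, all non-decreasing in $t$ and vanishing at $t=0$, with the following properties. The sum $f=f_++f_\times$ satisfies $f(t)\ge st$. For $(\circ,\bullet)=(+,\times)$ and for $(\circ,\bullet)=(\times,+)$:
\begin{enumerate}[(P1)]
\item $F_\circ(T,T)\ge f(T)+(g_\circ-s)T$;
\item $L_\circ(t,T):=f_\circ(T)-f_\circ(t)-F_\circ(T,T)+F_\circ(t,T)\ge0$;
\item if $t$ is a point of increase of $F_\circ(\cdot,T)$, then
\[
F_\bullet(T-t,T)\le C\,L_\circ(t,T).
\]
\end{enumerate}
\end{proposition}

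A \emph{point of increase} is one with no neighbourhood on which the function is constant. Under uniform convergence, a point of increase of the limit is a limit of points of increase. Thus (P3) passes to limits.

Let $X,Y,Z$ be independent, with $X$ of law $\mu$ and $Y,Z$ of law $\nu$. Put
\[
U=X+Y,\qquad V=XZ .
\]

\step{Sharing the entropy at one scale}

Fix $c\ge1$, and write $w'=M^c(w_{c+1}-w_c)$ for the next digit of $w$. Define
\begin{align*}
\cD_c^+&=\big(Y_c,\,V_c,\,Z_1,\,(Y'+V'/Z_1)_1\big),\\
\cD_c^\times&=\big(Z_c,\,U_c,\,X_1,\,(Z'+Z_1U'/X_1)_1\big),
\end{align*}
and
\begin{align*}
\kappa_c^+&=\E\big[\iota(Y_{c+1}\mid\cD^+_c)\bigm| Y_c,V_c,Z_1\big],\\
\kappa_c^\times&=\E\big[\iota(Z_{c+1}\mid\cD^\times_c)\bigm| Z_c,U_c,X_1\big].
\end{align*}
Let $I_c(w)$ be the $M$-adic interval of generation $c$ containing $w$. For such an interval $I$ of positive measure, let $\nu^I$ be the law of $Y'$ given $Y\in I$.

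\begin{lemma}\label{lem.split}
Let $0<\eta<1$, and let $m$ be large in terms of $\eta$. There are numbers $a_+(I),a_\times(I)\ge0$ with sum $H(\nu^I)$ such that, for all $c\ge1$,
\[
\E\big(\kappa_c^+-a_+(I_c(Y))\big)_+\le\eta,\qquad \E\big(\kappa_c^\times-a_\times(I_c(Z))\big)_+\le\eta .
\]
\end{lemma}

\begin{proof}
Let $\rho$ be the conditional law of $V'/Z_1$ given $(V_c,Z_1)$. Let $\sigma$ be the conditional law of $U'/X_1$ given $(U_c,X_1)$. These are random measures with $\Delta$-thin supports. The first is independent of $Y$, and the second is independent of $Z$. Hence $\kappa_c^+=\kappa^+(I_c(Y),\rho)$ and $\kappa_c^\times=\kappa^\times(I_c(Z),\sigma)$, where the two functions take values in $[0,H(\nu^I)]$ and satisfy
\begin{align*}
\kappa^+(I,\rho)&=H(\nu^I)+H(\rho)-H(\nu^I*\rho)+O(1/m),\\
\kappa^\times(I,\sigma)&=H(\nu^I)+H(\sigma)-H(\nu^I*\theta\sigma)+O(1/m).
\end{align*}
Here $\theta$ is any point of $I$, and $\theta\sigma$ is the dilate of $\sigma$. Submodularity of entropy gives
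\[
H(\rho*\theta\sigma)+H(\nu^I)\le H(\nu^I*\rho)+H(\nu^I*\theta\sigma)+O(1/m).
\]
Writing $d(\rho,\sigma,\theta)=|H(\rho\times\sigma)-H(\pi_\theta(\rho\times\sigma))|$, we obtain
\begin{equation}\label{eq.share}
\kappa^+(I,\rho)+\kappa^\times(I,\sigma)\le H(\nu^I)+d(\rho,\sigma,\theta)+O(1/m).
\end{equation}

Let $a_+(I)$ be the least number such that $\kappa^+(I,\rho)>a_+(I)$ has probability at most $\eta$ over $\rho$. Put $a_\times(I)=H(\nu^I)-a_+(I)$. The first assertion follows because $\kappa^+\le1$. For the second, sample $\rho$, $\sigma$ and $\theta\sim\nu$ independently, and take $I=I_c(\theta)$. Given $\sigma$ and $\theta$, the event $\kappa^+(I,\rho)\ge a_+(I)$ has probability at least $\eta$. So \eqref{eq.share} gives
\[
\eta\,\E\big(\kappa^\times(I,\sigma)-a_\times(I)\big)_+\le\E\, d(\rho,\sigma,\theta)+O(1/m).
\]
By Lemma \ref{lem.proj}, the right side is at most $\eta^2$ for large $m$, uniformly in $c$.
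\end{proof}

\step{Pre-processing}

Fix $\e>0$. We consider generations up to $n$, where $n\to\infty$ through tenth powers, and we put
\[
j=n^{8/10},\qquad\ell=n^{9/10}.
\]
For $\nu$-almost every $w$, the two functions $t\mapsto\sum_{1\le c<t}a_\circ(I_c(w))$ on $\{0,\dots,n\}$ are $1$-Lipschitz and vanish at $0$. So we can divide the points $w$ into $J=J(\e)$ classes, within each of which these functions agree up to $\e n$. The number $J$ does not depend on $m$ or $n$. Put $\eta=\e/(8J^2)$. Fix $m\ge1/\e$ as in Theorem \ref{thm.shm}, large enough for Lemma \ref{lem.split}. Choose a class of measure at least $1/J$. Let $f_+,f_\times$ be the two functions of one of its members, and let $f=f_++f_\times$.

The variables $\iota(Y_{c+1}\mid\cD_c^+)-\kappa_c^+$ are martingale differences for the filtration $(Y_c,V_c,Z_1)$, and they have bounded variance by (E3). So their partial sums are uniformly $o(n)$ with probability tending to one. The same applies to $\iota(Z_{c+1}\mid\cD_c^\times)-\kappa_c^\times$, to $\iota(Y_{c+1}\mid Y_c)-H(\nu^{I_c(Y)})$, and to the analogue of the latter for $Z$.

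Both $Y$ and $Z$ lie in the chosen class with probability at least $J^{-2}$. By Lemma \ref{lem.split} and Markov's inequality, there is therefore an event $G_0$ of probability at least $J^{-2}/2$ on which, for all $1\le t\le T\le n$,
\begin{gather}
\sum_{t\le c<T}\iota(Y_{c+1}\mid\cD_c^+)\le f_+(T)-f_+(t)+O(\e n),\label{eq.plus}\\
\sum_{t\le c<T}\iota(Z_{c+1}\mid\cD_c^\times)\le f_\times(T)-f_\times(t)+O(\e n),\label{eq.times}\\
\iota(Y_T)=f(T)+O(\e n),\qquad\iota(Z_T)=f(T)+O(\e n).\label{eq.mass}
\end{gather}
In particular $f(T)\ge sT-O(\e n)$.

Let $\PP_0=\PP(\cdot\mid G_0)$. Consider, under $\PP_0$, the informations
\[
\iota(Z_{t+j}\mid Z_t,Y_T,V_T),\qquad\iota(Y_{t+j}\mid Y_t,Z_T,U_T),
\]
for $t\in j\Z\cap[0,n]$ and $T\in\ell\Z\cap[0,n]$. There are $O(n^{3/10})$ of them, and by (E3) they are all at most $2j$ with probability tending to one. So their integer parts are constant on some event $G\subset G_0$ with $\PP_0(G)\ge M^{-\sqrt n}$.

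\emph{From now on, probabilities, informations and entropies refer to $\PP(\cdot\mid G)$.} The purpose of the last refinement is the following implication, for fixed $\gamma>0$ and for $t,T$ as above:
\begin{equation}\label{eq.conc}
\begin{gathered}
\text{if }H(Z_{t+j}\mid Z_t,Y_T,V_T)\ge\gamma j,\text{ then}\\
\iota(Z_{t+j}\mid Z_t,Y_T,V_T)\ge\gamma j/2\text{ with probability at least }1-1/n .
\end{gathered}
\end{equation}
Indeed, by (E1) the $\PP_0$-information is at least $\gamma j-1$ on $G$. Conditioning on $G$ lowers it by at most $-\log\PP_0(G\mid Z_t,Y_T,V_T)$, which is at most $\sqrt n+\log n$ with probability at least $1-1/n$. The same implication holds for $Y$.

Define
\[
F_+(t,T)=H(Y_t\mid Z_T,U_T),\qquad F_\times(t,T)=H(Z_t\mid Y_T,V_T).
\]
These functions are $2$-Lipschitz in each variable, non-decreasing in $t$, and $O(1)$ at $t=0$. By \eqref{eq.mass}, the bound on $\mu$ and the lower bound on the probability of $G$,
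\[
H(X_T,Y_T,Z_T)\ge sT+2f(T)-O(\e n).
\]
Also $H(Z_T)\le f(T)+O(\e n)$ by (E1), and $H(U_T)\le(2s-g_+)T+O(1)$ by \eqref{eq.fail}. Since $(Y_T,U_T)$ almost determines $X_T$, we get
\begin{equation}\label{eq.fibre}
F_\circ(T,T)\ge f(T)+(g_\circ-s)T-O(\e n)
\end{equation}
for $\circ=+$. The same argument gives this for $\circ=\times$.

\step{An upper bound for the transverse entropy}

For $t\ge1$ define
\begin{equation}\label{eq.xi}
\xi^t=V+YZ_t=ZU-Y(Z-Z_t),\qquad\cF^t_b=(Z_t,\,Y_b,\,\xi^t_{t+b}).
\end{equation}
For fixed $t$ the variables $\cF_b^t$ form a filtration in $b\ge0$. We omit the superscript when $t$ is fixed. Write $c=t+b$, and put
\[
e_b=\big(\iota(\xi_{c+1}\mid\cF_b,Y_{b+1})-2\Delta\big)_+ .
\]

\begin{lemma}\label{lem.upper}
For $1\le t\le T\le n$,
\[
\sum_{b<T-t}\E e_b\le f_\times(T)-f_\times(t)-F_\times(T,T)+F_\times(t,T)+O(\e n).
\]
\end{lemma}

\begin{proof}
By \eqref{eq.xi}, the pair $(\cF_b,Z_c)$ determines $U$ up to an error $O(M^{-c})$. By thinness there are then $O(M^{2\Delta})$ possibilities for $(Z_{c+1},U_{c+1})$. Together with $Y_{b+1}$, this last pair almost determines $\xi_{c+1}$. So by (E3),
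\[
\E\big(\iota(\xi_{c+1}\mid\cF_b,Y_{b+1},Z_c)-2\Delta\big)_+=O(1/m).
\]
The difference
\[
\iota(\xi_{c+1}\mid\cF_b,Y_{b+1})-\iota(\xi_{c+1}\mid\cF_b,Y_{b+1},Z_c)
\]
has mean at most $I(Z_c;\cF_{b+1}\mid\cF_b)$. By (E2), its negative part has mean $O(1/m)$. Thus
\[
\E e_b\le I(Z_c;\cF_{b+1}\mid\cF_b)+O(1/m).
\]
Next we have the telescoping identity
\[
I(Z_c;\cF_{b+1}\mid\cF_b)=H(Z_c\mid\cF_b)-H(Z_{c+1}\mid\cF_{b+1})+H(Z_{c+1}\mid Z_c,\cF_{b+1}).
\]
Since $H(Z_t\mid\cF_0)=0$, it follows that
\[
\sum_{b<T-t}\E e_b\le\sum_{b<T-t}H(Z_{c+1}\mid Z_c,\cF_{b+1})-H(Z_T\mid\cF_{T-t})+O(\e n).
\]

The triple $(Z_t,Y_T,V_T)$ almost determines $\cF_{T-t}$, and so
\[
H(Z_T\mid\cF_{T-t})\ge F_\times(T,T)-F_\times(t,T)-O(1/m).
\]
To bound the remaining sum, write
\[
\xi=Z_cU_c-Y(Z_c-Z_t)+\big[Z_c(U-U_c)+X(Z-Z_c)\big].
\]
The pair $(Z_c,\cF_{b+1})$ almost determines $U_c$, and hence $X_1$. For each value of $U_c$, it determines the square bracket up to $O(M^{-c-1})$. The bracket equals $M^{-c}X_1(Z'+Z_1U'/X_1)+O(M^{-c-1})$. Therefore $(Z_c,\cF_{b+1})$ almost determines $\cD_c^\times$, and
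\[
H(Z_{c+1}\mid Z_c,\cF_{b+1})\le H(Z_{c+1}\mid\cD_c^\times)+O(1/m).
\]
The lemma now follows from (E1) and \eqref{eq.times}.
\end{proof}

\step{A lower bound for the transverse entropy}

\begin{lemma}\label{lem.lower}
Fix $\gamma>0$, and let $n$ be large. Suppose that $T\in\ell\Z\cap[0,n]$ and $t_1<t_2\le T$ satisfy $F_\times(t_2,T)-F_\times(t_1,T)\ge\gamma n$. Then for some $t\in[t_1,t_2]$,
\[
F_+(T-t,T)\le C\sum_{b<T-t}\E e_b+O(\e n).
\]
\end{lemma}

\begin{proof}
For $t\in j\Z\cap[1,n]$ and $b\in\ell\Z\cap[0,n]$, put $\cC=\cF_b^t$ and
\[
h=M^b(Y_{b+\ell}-Y_b),\quad k=M^t(Z_{t+\ell}-Z_t),\quad\omega=M^{t+b}(\xi^t_{t+b+\ell}-\xi^t_{t+b}).
\]
We check the hypotheses of Lemma \ref{lem.local}. Hypothesis (c) holds because $B$ is $\Delta$-thin.

The triple $(\cC,h,\omega)$ is equivalent to $\cF^t_{b+\ell}$. Hence
\begin{equation}\label{eq.tel1}
I(k;h,\omega\mid\cC)=H(Z_{t+\ell}\mid\cF_b^t)-H(Z_{t+\ell}\mid\cF^t_{b+\ell}).
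\end{equation}
With $W=(\omega+hk)_\ell\in[0,2)$, we have
\[
\xi^{t+\ell}=\xi^t_{t+b}+Y_b(Z_{t+\ell}-Z_t)+M^{-t-b}W+O(M^{-t-b-\ell}).
\]
So $(\cC,k,W)$ and $\cF_b^{t+\ell}$ almost determine each other, and
\begin{equation}\label{eq.tel2}
I(h;k,W\mid\cC)=H(Y_{b+\ell}\mid\cF_b^t)-H(Y_{b+\ell}\mid\cF_b^{t+\ell})+O(1/m).
\end{equation}
All the entropies on the right of \eqref{eq.tel1} and \eqref{eq.tel2} lie in $[0,\ell]$. The first expression telescopes in $b$, and the second telescopes in $t$ along progressions of step $\ell$. So both have average $O(\ell^2/n+1)=o(\ell)$ over all pairs $(t,b)$. Both are non-negative. Consequently, for all but a proportion $o(1)$ of the values $t$, hypothesis (a) holds for all but a proportion $o(1)$ of the values $b$.

By assumption, a proportion at least $\gamma/4$ of the values $t$ lie in $[t_1,t_2-j]$ and satisfy $H(Z_{t+j}\mid Z_t,Y_T,V_T)\ge\gamma j/2$. Fix such a $t$ for which (a) holds for all but a proportion $o(1)$ of the values $b$. If $t+b+\ell\le T$, then $(Z_t,Y_T,V_T)$ almost determines $\cF^t_{b+\ell}$. So (b) follows from \eqref{eq.conc} and (E2).

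Finally, by \eqref{eq.xi}, the triple $(Y_b,Z_T,U_T)$ almost determines $\cC$. Thus
\[
H(h\mid\cC)\ge F_+(b+\ell,T)-F_+(b,T)-O(1/m).
\]
The variable $e$ in Lemma \ref{lem.local} is $e_b+\dots+e_{b+\ell-1}$. Apply that lemma and sum over $b\le T-t-\ell$. The exceptional values of $b$ and the last incomplete block contribute $o(n)$.
\end{proof}

\step{Exchanging the roles, and passing to the limit}

Steps 3 and 4 remain valid when $(Z,U,\times)$ and $(Y,V,+)$ are exchanged. In place of \eqref{eq.xi} one uses
\[
\xi^t=-ZU+ZY_t=-V-Z(Y-Y_t),\qquad\cF_b^t=(Y_t,\,Z_b,\,\xi^t_{t+b}).
\]
The only computation that changes is the last one in Lemma \ref{lem.upper}. It becomes
\[
-\xi=V_c+Z(Y_c-Y_t)+\big[(V-V_c)+Z(Y-Y_c)\big].
\]
This shows that $(Y_c,\cF_{b+1})$ almost determines $\cD_c^+$, and one then applies \eqref{eq.plus}.

Divide the arguments and values of $f_\circ$ and $F_\circ$ by $n$. Take uniform limits along subsequences, first as $n\to\infty$ and then as $\e\to0$. Property (P1) is \eqref{eq.fibre}. Property (P2) follows from Lemma \ref{lem.upper}, since $e_b\ge0$. For (P3), combine Lemmas \ref{lem.upper} and \ref{lem.lower} on arbitrarily short intervals around the point of increase. This proves Proposition \ref{prop.profiles}.

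\section{The sum-product inequality}\label{sec.optimise}

We complete the proof of Theorem \ref{thm.box} by showing that Proposition \ref{prop.profiles} is incompatible with $\sqrt{g_+}+\sqrt{g_\times}>\sqrt s$. This inequality implies that
\[
\gamma:=g_++g_\times-s/2>0 .
\]
Adding the definitions of $L_+$ and $L_\times$, and using (P1) and $f(t)\ge st$, gives
\begin{equation}\label{eq.budget}
L_+(t,T)+L_\times(t,T)+s(t-T/2)+\gamma T\le F_+(t,T)+F_\times(t,T).
\end{equation}

\step{One fibre is always the earlier}

We claim that $F_+(T/2,T)\ne F_\times(T/2,T)$ for every $T>0$. Suppose that both equal $\lambda$, and omit the argument $T$. By \eqref{eq.budget}, $\lambda>0$. Let $T/2+r$ be the largest $t\le T$ at which both functions equal $\lambda$. Then \eqref{eq.budget} gives $sr\le2\lambda$. Applying \eqref{eq.budget} again gives
\[
L_+(t),\,L_\times(t)\le4\lambda\qquad\text{for }|t-T/2|\le r .
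\]

One of the two functions has a point of increase in $[T/2-r,T/2]$. This is clear if $r=T/2$. Otherwise $T/2+r$ is a point of increase of one of them, say $F_\times$. Then (P3) gives $F_+(T/2-r)\le4C\lambda<\lambda$, so $F_+$ has such a point.

Let $t\in[T/2-r,T/2]$ be a point of increase of $F_\circ$. By (P3),
\[
\lambda\le F_\bullet(T-t)\le4C\lambda<\lambda .
\]
This contradiction proves the claim.

\step{Normalisation}

The conditions are symmetric in $+$ and $\times$. If $g_+$ and $g_\times$ are both less than $4s/9$, then both exceed $s/9$. So, by Step 1 and continuity, we may assume that one of the following holds:
\begin{enumerate}[(i)]
\item $g_+\ge4s/9$;
\item $g_+\ge s/9$, and $F_+(T/2,T)\ge F_\times(T/2,T)$ for all $T$.
\end{enumerate}

Let $a=\liminf_{t\to0}f_+(t)/t$. All of our conditions are homogeneous. Rescale along a sequence that realises this lower limit, and pass to a locally uniform limit. We may then assume that the functions are defined for all $0\le t\le T<\infty$, and that
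\[
f_+(1)=a,\qquad f_+(t)\ge at\quad\text{for all }t .
\]
Put $\phi(T)=(s-g_\times)T-f_+(T)$. By (P1) and (P2),
\begin{equation}\label{eq.basic}
g_+T\le F_+(T,T)\le f_+(T),\qquad0\le f_\times(T)-F_\times(T,T)\le\phi(T).
\end{equation}
In particular $2Cs=s/9\le g_+\le a<s$.

\step{Choosing the scale}

Suppose that $T>0$ satisfies $\phi(T)<s-a$. Let $t$ be the first point of increase of $F_\times(\cdot,T)$, which exists by (P1). Then $F_\times(t,T)=0$, so
\[
0\le L_\times(t,T)<s-a-f_\times(t).
\]
Since $f_\times(1)\ge s-a$, we have $t<1$. Hence $f_\times(t)\ge st-a$, and $L_\times(t,T)\le s(1-t)$. By (P3) and (P2),
\begin{align}
F_+(T-t,T)&\le Cs(1-t),\label{eq.early}\\
F_+(T,T)&\le f_+(T)-f_+(T-t)+Cs(1-t).\label{eq.total}
\end{align}
Using $f_+(T-t)\ge a(T-t)$ and $a\ge2Cs$, we obtain
\begin{equation}\label{eq.key}
F_+(T,T)\le f_+(T)-a(T-1)-Cs(1-t).
\end{equation}

The right side of \eqref{eq.total} is bounded, because $f_+$ is Lipschitz, while the left side is at least $g_+T$. So $\phi(T)<s-a$ fails for large $T$. As $\phi(0)=0$, there is a least $T_0>0$ with $\phi(T_0)=s-a$. Letting $T$ increase to $T_0$ in \eqref{eq.key} gives
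\[
g_+T_0\le f_+(T_0)-a(T_0-1).
\]
We also have $aT_0\le f_+(T_0)=(s-g_\times)T_0-(s-a)$. Put
\[
P=\frac a{T_0},\qquad Q=(s-a)\Big(1-\frac1{T_0}\Big).
\]
The last two facts become
\begin{equation}\label{eq.PQ}
g_++g_\times\le P+Q,\qquad g_\times\le Q .
\end{equation}
In particular $T_0>1$.

\step{Conclusion}

By \eqref{eq.PQ},
\[
0<\gamma\le P+Q-\frac s2=\frac{(2a-s)(2-T_0)}{2T_0}.
\]
So there are two possibilities.

Suppose first that $a>s/2$ and $T_0<2$. Then $Q\le P$. The function $x\mapsto\sqrt x+\sqrt{P+Q-x}$ is increasing on $[0,Q]$. So \eqref{eq.PQ} and Cauchy--Schwarz give
\[
\sqrt{g_+}+\sqrt{g_\times}\le\sqrt P+\sqrt Q\le\sqrt s,
\]
contrary to \eqref{eq.fail}.

Suppose next that $a<s/2$ and $T_0>2$. Then $P+Q\le s-a\le s-g_+$, so $2g_++g_\times\le s$. In case (i), write $g_+=p^2s$ with $2/3\le p<1$. By \eqref{eq.fail},
\[
2g_++g_\times>(2p^2+(1-p)^2)s\ge s,
\]
which is a contradiction. In case (ii), Step 3 applies with $T=2$. Put $\lambda=F_+(1,2)$. By \eqref{eq.early}, $\lambda\le Cs(1-t)$. By \eqref{eq.key},
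\[
L_+(1,2)\ge Cs(1-t)+\lambda\ge2\lambda\ge F_+(1,2)+F_\times(1,2).
\]
This contradicts \eqref{eq.budget}. Theorem \ref{thm.box}, and with it Theorem \ref{thm.main}, is proved.

\section{The examples}\label{sec.examples}

We prove Theorem \ref{thm.example}. A point of $A$ or $B$ is built by applying small translations and small dilations to a starting point. Their order is chosen so that a translation of size $\delta^q$ remains a translation, and a dilation of size $\delta^p$ remains a dilation, down to scale $\delta$. In this section subscripts are ordinary indices, and $o(1)$ refers to $M\to\infty$.

\step{Construction}

Let $M$ be large, and put $H=\lceil M^{ps}\rceil$, $K=\lceil M^{qs}\rceil$ and $R=100$. Set
\[
\kappa=RH,\qquad\Lambda=R^2HK,\qquad\tau=\frac1{RK}.
\]
Since $s<1/2$, we have $\Lambda\kappa K=o(M)$. Put $i^+=\lfloor i/q\rfloor-3$ and $i^\times=\lfloor i/p\rfloor-3$. Both are injective in $i$. Fix $i_0\ge3$ such that $i^+>i$ and $i^\times>i$ for all $i\ge i_0$.

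Let $\sigma\in\{0,1\}$. Given digits $h_i\in\{0,\dots,H-1\}$ and $k_i\in\{0,\dots,K-1\}$ for $i\ge i_0$, define
\[
S_i(x)=x+h_i\big(M^{-i}+\sigma\Lambda M^{-i^+}\big),\qquad D_i(x)=x\exp\big(k_i(\kappa M^{-i}+\sigma\tau M^{-i^\times})\big).
\]
Apply all of these maps to a starting point $x_0$, with $S_i$ applied at time $i/q$ and $D_i$ at time $i/p$. Ties are broken in any fixed way. Let $A$ be the set of limits obtained with $(x_0,\sigma)=(1,1)$. Let $B$ be the set of limits obtained with $(x_0,\sigma)=(\Lambda,0)$.

Now allow the digits to vary over the real intervals $[0,H-1]$ and $[0,K-1]$. All intermediate points, and the limit $x$, equal $(1+o(1))x_0$. The dilations applied after $S_i$ have indices at least $pi/q$, so their combined ratio is $1+O(M^{1-pi/q})$. The translations applied after $D_i$ have indices at least $qi/p$, so they contribute $O(M^{1-qi/p})$ to $x$. Since $i+pi/q=i/q$ and $i+qi/p=i/p$, we get
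\begin{equation}\label{eq.deriv}
\begin{aligned}
\frac{\partial x}{\partial h_i}&=M^{-i}+\sigma\Lambda M^{-i^+}+O(M^{-i^+-1}),\\
\frac{\partial\ln x}{\partial k_i}&=\kappa M^{-i}+\sigma\tau M^{-i^\times}+O(M^{-i^\times-1}).
\end{aligned}
\end{equation}

\step{A separation principle}

Let $\Phi$ be a function of variables $z_1,z_2,\dots$ on a convex set, where $z_l$ ranges within $[0,n_l-1]$. Suppose that
\begin{equation}\label{eq.lacunary}
w_l/2\le\frac{\partial\Phi}{\partial z_l}\le2w_l,\qquad w_l\ge50\,n_{l+1}w_{l+1}.
\end{equation}
The functions to which we apply this are continuous in the product topology. By the mean value theorem, two integer sequences that first differ at place $l$ have images at distance between $w_l/4$ and $3n_lw_l$. So an interval shorter than $w_l/4$ that contains the image of an integer sequence determines $z_1,\dots,z_l$. Conversely, these variables determine the image up to an error $w_l$.

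By \eqref{eq.deriv}, the principle applies to $x$ itself, with weight $x_0\kappa M^{-i}$ for $k_i$ and weight $M^{-i}$ for $h_i$. Thus $A$ and $B$ are Ahlfors regular, of dimension $\log_M(HK)\ge s$.

\step{Sums and products}

Let $x\in A$ have digits $h_i,k_i$, and let $y\in B$ have digits $h_i',k_i'$. Regard $x+y$ as a function of the variables in the following table. By \eqref{eq.deriv}, its partial derivatives equal the listed weights up to factors $1+o(1)$.
\[
\begin{array}{c|cccc}
\text{variable}&k_i'&h_i&k_i&h_i+h_i'\\\hline
\text{weight}&\Lambda\kappa M^{-i}&\Lambda M^{-i^+}&\kappa M^{-i}&M^{-i}\\
n_l&K&H&K&2H
\end{array}
\]
Assign the variable $h_i$ to level $i^+$, and the other three to level $i$. Order the variables by level, and within a level as in the table. Then \eqref{eq.lacunary} holds, because $\kappa=RH$, $\Lambda=RK\kappa$ and $\Lambda\kappa K=o(M)$.

Any $L$ consecutive levels contain at most $qL+O(1)$ of the variables $h_i$. So the intersection of $A+B$ with an interval of length $M^{-i}$ can be covered by $O_M((2H^{1+q}K^2)^L)$ intervals of length $M^{-i-L}$. Therefore
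\[
\dima(A+B)\le(p+pq+2q)s+o(1)=(2-p^2)s+o(1).
\]

For $\ln(xy)$ the table is as follows, with $k_i$ assigned to level $i^\times$.
\[
\begin{array}{c|cccc}
\text{variable}&k_i+k_i'&h_i&k_i&h_i'\\\hline
\text{weight}&\kappa M^{-i}&M^{-i}&\tau M^{-i^\times}&\Lambda^{-1}M^{-i}\\
n_l&2K&H&K&H
\end{array}
\]
Again \eqref{eq.lacunary} holds, because $RK\tau=1$ and $\tau=RH/\Lambda$. Therefore
\[
\dima(AB)\le(q+pq+2p)s+o(1)=(2-q^2)s+o(1).
\]

Finally let $x,y\in A$, and use the same variables and levels. Separation may now fail. However, \eqref{eq.deriv} still shows that the partial derivative in any variable of level $i$ is $O(M^{1-i})$. So the variables of level at most $L$ determine $x+y$, or $\ln(xy)$, up to an error $O_M(M^{-L})$. The same count then gives the stated bounds for $\ubox(A+A)$ and $\ubox(AA)$. Taking $M$ large completes the proof of Theorem \ref{thm.example}.

\end{document}
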